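\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}

\title[Poisson statistics for periodic operators]{Poisson statistics for periodic Schr\"odinger operators and the Berry--Tabor conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\begin{abstract}
We prove that for almost every smooth periodic potential on $\R^d$, $d\geq2$, the distinct eigenvalues of the Schr\"odinger operator on the torus of side $N$ have Poisson statistics as $N\to\infty$. This holds on the scale of the mean spacing and throughout the spectrum. It follows from a general criterion in terms of the jets of spectral band functions. The same criterion proves the Berry--Tabor conjecture, including the exponential law for consecutive gaps, for almost every positively curved surface of revolution.
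\end{abstract}

\maketitle

\section{Introduction and main results}

The spectrum of a periodic operator on a torus with $N^d$ cells is a sample of its Bloch variety: it consists of the values of the spectral band functions on the grid $N^{-1}\Z^d$. See \cite{ku} for background. McKenzie and Sabri \cite{ms} showed that a periodic graph operator is quantum ergodic if exact coincidences among these values are rare. Liu \cite{liuqe} related such overlaps to the factorization of the Bloch variety and treated all discrete periodic Schr\"odinger operators on $\Z^d$. For Schr\"odinger operators on $\R^d$, irreducibility of the Bloch variety \cite{liubloch} and generic nondegeneracy of band edges \cite{ty} have been established recently.

Quantum ergodicity describes the eigenfunctions. The corresponding problem for the eigenvalues concerns approximate overlaps, at the scale $N^{-d}$ of the mean spacing. Berry and Tabor \cite{bt} conjectured that on the scale of the mean spacing the eigenvalues of a generic integrable system with at least two degrees of freedom form a Poisson process. A periodic operator is such a system, the quasimomenta being the conserved quantities.

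{\bf Question 1:} Do the eigenvalues of a generic periodic Schr\"odinger operator on large tori have Poisson statistics? Is the same true of the high eigenvalues of the Laplacian on a generic surface of revolution?

Most rigorous work on the conjecture concerns correlations of a fixed order; see the survey \cite{mar}. The pair correlation is Poisson for almost every flat two-torus (Sarnak \cite{sar}), and under Diophantine conditions for flat tori without and with flux lines (Eskin, Margulis and Mozes \cite{emm}; Marklof \cite{mar2}). VanderKam \cite{van} obtained correlations of any given order for almost every flat torus of sufficiently high dimension. Aistleitner, Blomer and Radziwi{\l}{\l} \cite{abr} obtained the triple correlation on average over flat two-tori. The results closest to ours are those of Sinai \cite{sin} and Major \cite{maj}, who proved a full Poisson law for lattice points near a random curve. Their curves are not twice differentiable, and this roughness is the source of independence. Spectral band functions, in contrast, are piecewise analytic. To our knowledge, the full Poisson law has not been proved before for a periodic Schr\"odinger operator, or for the Laplacian on a fixed compact surface.

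We answer both parts of Question 1 positively. We begin with a criterion that does not refer to any operator.

Let $\cF$ be a real separable Fr\'echet space, and let $e_1,e_2,\dots$ be a finite or infinite linearly independent sequence with dense span. Consider a random element
\begin{equation}\label{law}
v=v_0+\sum_i\omega_ie_i,
\end{equation}
where $v_0\in\cF$, the $\omega_i$ are independent real random variables with absolutely continuous laws, and the series converges almost surely. Throughout the paper, \emph{almost every} $v$ refers to an arbitrary fixed law of this form. For example, $v$ may be an arbitrarily small real analytic random perturbation of a given function $v_0$. In finite dimension our statements hold Lebesgue almost everywhere, since the $\omega_i$ may be Gaussian.

Let $d\geq2$. We regard $\N\times\R^d$ as a disjoint union of copies of $\R^d$, one for each band, and denote its points by $k$ or $\kappa$. Fix $\alpha\in\R^d$, and let $\Lambda_N$ be the grid $N^{-1}(\Z^d+\alpha)$ in every copy.

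\begin{definition}
A \emph{band family} over an open set $\mathcal O\subset\cF$ consists of an open set $\cR\subset\mathcal O\times(\N\times\R^d)$ and real functions $\lambda(v,k)$, $\mu(v,k)$ on $\cR$ with $\nabla_k\lambda\neq0$. We require that all their derivatives in $k$ and along the vectors $e_i$ exist and are continuous on $\cR$. We write $\cR_v=\{k:(v,k)\in\cR\}$ and usually omit $v$ from $\lambda$ and $\mu$.

Multisets $\Sigma_N\subset\R$, $N\ge1$, are \emph{spectra for $v$} if the following conditions hold.
\begin{enumerate}
\item[(S1)] For every compact $\cC\subset\cR_v$, the multiset $\Sigma_N$ contains a submultiset of the form $\{\lambda(k)+N^{-d}\mu(k)+o(N^{-d}):k\in\cC\cap\Lambda_N\}$, with an error uniform in $k$.
\item[(S2)] There is $\rho\in L^1_{\rm loc}(\R)$ such that for all $\phi\in C_c(\R)$,
\[
\lim_{N\to\infty}N^{-d}\sum_{E\in\Sigma_N}\phi(E)=\int_{\cR_v}\phi(\lambda(k))\,dk=\int\phi(E)\rho(E)\,dE.
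\]
\end{enumerate}
\end{definition}

The $3$-jet of a function at a point is the list of its derivatives of order at most $3$ at that point.

\begin{definition}
We distinguish two cases.

\emph{Case I.} Distinct points $\kappa_1,\dots,\kappa_r\in\cR_v$ form a \emph{free tuple} if the $3$-jets of $k\mapsto\partial_e\lambda(v,k)$ at these points can be prescribed arbitrarily by the choice of $e\in\operatorname{span}\{e_i\}$. We call $v$ \emph{$m$-free} if every tuple of at most $m$ distinct points is free. In this case $N$ runs through all positive integers.

\emph{Case II.} Here $d=2$, $\cR_v=(0,\infty)^2$ and $\lambda(v,k)=k_1^2\Phi(v,k_2/k_1)$ with $\Phi>0$. Points with distinct slopes $k_2/k_1$ form a \emph{free tuple} if the $3$-jets of $\partial_e\Phi(v,\cdot)$ at these slopes can be prescribed arbitrarily. We call $v$ \emph{$m$-free} if every tuple of at most $m$ points with distinct slopes is free. In this case $N$ runs through the powers of $2$.
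\end{definition}

\begin{theorem}\label{thmgen}
Assume that almost every $v\in\mathcal O$ is $m$-free. Then almost every $v\in\mathcal O$ has the following property. If $\Sigma_N$ are spectra for $v$, and $\phi,f\in C_c(\R)$ satisfy $\phi\geq0$ and $0\leq f\leq1$, then
\begin{multline}\label{main}
\limsup_{N\to\infty}\left|\int\phi(E)\Big(\prod_{E'\in\Sigma_N}\big(1-f(N^d(E'-E))\big)-e^{-\rho(E)\|f\|_1}\Big)dE\right|\\
\leq\frac2{m!}\int\phi(E)\big(\rho(E)\|f\|_1\big)^m\,dE.
\end{multline}
If the assumption holds for every $m$, then the left-hand side is zero.
\end{theorem}

Our main application is to $H=-\Delta+V$ with $V\in C^\infty(\T^d;\R)$, where $\T^d=\R^d/\Z^d$. Let $\lambda_V^1(k)\leq\lambda_V^2(k)\leq\cdots$ be the eigenvalues of $H$ under the condition
\begin{equation}\label{floq}
\psi(x+n)=e^{2\pi ik\cdot n}\psi(x),\qquad n\in\Z^d.
\end{equation}
The density of states $\rho_V$ is defined by $\int\phi\rho_V=\sum_s\int_{[0,1]^d}\phi(\lambda_V^s(k))\,dk$. Since $\lambda_V^s(-k)=\lambda_V^s(k)$, nearly all eigenvalues on a large torus come in equal pairs. We therefore let $E_1^N<E_2^N<\cdots$ be the \emph{distinct} eigenvalues of $H$ on $\R^d/N\Z^d$.

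\begin{theorem}\label{thmsch}
Let $d\geq2$. For almost every $V\in C^\infty(\T^d;\R)$ the following statements hold for every bounded open interval $I$.
\begin{enumerate}
\item Let $E$ be uniformly distributed in $I$. As $N\to\infty$, the point process $\{N^d(E_i^N-E)\}_{i\geq1}$ converges in distribution to the process which, given $E$, is Poisson with constant intensity $\rho_V(E)/2$.
\item For every $t\geq0$,
\[
\lim_{N\to\infty}\frac{\#\{i:E_i^N\in I,\ N^d(E_{i+1}^N-E_i^N)>t\}}{N^d}=\int_I\frac{\rho_V(E)}2\,e^{-t\rho_V(E)/2}\,dE.
\]
\end{enumerate}
\end{theorem}

Taking $t=0$ shows that all but $o(N^d)$ of the eigenspaces with energy in $I$ are spanned by one Bloch wave and its conjugate. Thus the Poisson statistics are accompanied by extended eigenfunctions, unlike those found by Molchanov \cite{mol} and Minami \cite{min} for disordered systems.

Next we consider the setting of \cite{liuqe}. Let $\cF_{Q,D}$ be the finite dimensional real space of $Q\times Q$ matrix functions
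\[
A(k)=\sum_{n\in\Z^d,\ \|n\|_\infty\leq D}A_ne^{2\pi in\cdot k},\qquad A_{-n}=A_n^*.
\]
These are the Floquet matrices of self-adjoint periodic graph operators of range at most $D$.

\begin{theorem}\label{thmgraph}
Let $d\geq2$, $m\geq1$ and $D\geq2m+1$. Let $\Sigma_N$ consist of the eigenvalues of the matrices $A(r/N)$, $r\in\{0,\dots,N-1\}^d$. Then for Lebesgue almost every $A\in\cF_{Q,D}$, the estimate \eqref{main} holds with $\rho$ equal to the density of states of $A$.
\end{theorem}

Finally we turn to the high energy limit on a fixed surface. Let $g_0$ be the round metric on $S^2$ and $z\in[-1,1]$ the height function. Up to isometry, every smooth metric of revolution on $S^2$ has the form $g=e^{2u(z)}g_0$ with $u\in C^\infty([-1,1];\R)$. We call $g$ \emph{simple} if the length of the parallels has exactly one critical point in $(-1,1)$, and this point is nondegenerate. This is an open condition on $u$. It holds whenever $g$ has positive curvature.

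\begin{theorem}\label{thmsurf}
For almost every $u$ for which $g=e^{2u}g_0$ is simple, the distinct eigenvalues $E_1<E_2<\cdots$ of $-\Delta_g$ have the following properties, where $\rho=\operatorname{Area}(S^2,g)/(8\pi)$.
\begin{enumerate}
\item If $E$ is uniformly distributed in $[0,L]$, then $\{E_i-E\}_{i\geq1}$ converges in distribution, as $L\to\infty$, to the Poisson process with intensity $\rho$.
\item For every $t\geq0$,
\[
\lim_{M\to\infty}\frac1M\#\{i\leq M:\rho(E_{i+1}-E_i)>t\}=e^{-t}.
\]
\end{enumerate}
\end{theorem}

\begin{remark}
The limits in Theorems \ref{thmsch} and \ref{thmsurf} hold for an individual potential or surface, without passing to a subsequence. The proof does not identify an explicit example. It also does not give the exact Poisson law within a family with finitely many parameters, such as flat tori or discrete Schr\"odinger operators of a fixed period.
\end{remark}

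Let us explain the proof. The values of a smooth function at many nearby grid points are strongly dependent, so we do not try to compute all correlation functions. We cut the bands into small pieces and show that two kinds of correlations already determine the limit process: those with one point in each of several pieces, and those in which a single piece contributes two points. We control these by a variance estimate and the Borel--Cantelli lemma, a method used for pair correlations in \cite{sar}. The two-point term plays the role of Minami's estimate \cite{min}. The variance involves at most four points in each piece, and for this reason $3$-jets suffice. For Schr\"odinger operators we then prove that almost surely \emph{all} tuples are free, using the second variation of the band functions under rapidly oscillating perturbations.

\section{Proof of Theorem \ref{thmgen}}

Put $\lambda_N=\lambda+N^{-d}\mu$ and $F(t)=f(N^dt)$. For nonnegative $\chi,\chi'\in C_c(\cR_v)$ define
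\begin{align*}
X[\chi](E)&=\sum_{k\in\Lambda_N}\chi(k)F(\lambda_N(k)-E),\\
X[\chi,\chi'](E)&=\sum_{\substack{k,k'\in\Lambda_N\\k\neq k'}}\chi(k)\chi'(k')F(\lambda_N(k)-E)F(\lambda_N(k')-E),\\
\bar X[\chi](E)&=\|f\|_1\int_{\{\lambda=E\}}\frac{\chi\,dS}{|\nabla\lambda|}.
\end{align*}
The function $\bar X[\chi]$ is continuous. It is $O(\tau^{d-1})$ if $\chi\leq1$ is supported in a set of diameter $\tau$ inside a fixed compact subset of $\cR_v$. We write $\rightharpoonup$ for convergence, as $N\to\infty$, of the integrals against every $\phi\in C_c(\R)$.

The following proposition is proved in Section \ref{secvar}.

\begin{proposition}\label{prop}
Let $\kappa_1,\dots,\kappa_r$ be a free tuple for $v^0$. There are a neighborhood $\cU$ of $v^0$ and disjoint open balls $U_j\ni\kappa_j$ such that the following holds for almost every $v\in\cU$. For all nonnegative $f\in C_c(\R)$, $\chi_0\in C_c(U_1)$ and $\chi_j\in C_c(U_j)$, $1\le j\le r$,
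\begin{align}
X[\chi_1]X[\chi_2]\cdots X[\chi_r]&\rightharpoonup\bar X[\chi_1]\bar X[\chi_2]\cdots\bar X[\chi_r],\label{cor1}\\
X[\chi_0,\chi_1]X[\chi_2]\cdots X[\chi_r]&\rightharpoonup\bar X[\chi_0]\bar X[\chi_1]\bar X[\chi_2]\cdots\bar X[\chi_r].\label{cor2}
\end{align}
\end{proposition}

\begin{proof}[\bf Proof of Theorem \ref{thmgen}]
By the Lindel\"of property, countably many of the sets $\cU\times U_1\times\cdots\times U_r$ cover all pairs consisting of a parameter and a free tuple. Fix an $m$-free $v$ outside the corresponding null sets.

We first claim that if $\chi_1,\dots,\chi_r$ have disjoint compact supports in $\cR_v$, then \eqref{cor1} holds for $r\leq m$, and \eqref{cor2} holds with $\chi_0=\chi_1$ for $r\leq m-1$. Both sides are multilinear in the weights. By a fine partition of unity, it suffices to treat weights whose product is supported near one point of the product of the supports. If $\lambda$ does not take the same value at all entries of this point, then both sides vanish for large $N$. Otherwise the distinct entries form a free tuple; in Case II we use that distinct points with equal $\lambda$ have distinct slopes. Proposition \ref{prop} now applies. We use \eqref{cor2} if the first two entries coincide, and \eqref{cor1} if all entries are distinct. This proves the claim.

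Let $\delta>0$. Choose a finite union of closed cubes $\cC\subset\cR_v$ such that $\|f\|_1\int_{\cR_v\setminus\cC}\phi(\lambda)\,dk<\delta/2$. Given $0<\eta<1$, subdivide $\cC$ and choose finitely many continuous functions $0\leq\chi_i\leq1$ with disjoint supports in $\cC$ such that, with $S=\sum_i\bar X[\chi_i]$,
\begin{equation}\label{choice}
\bar X[\chi_i]\leq\eta,\qquad\int\phi\,(\rho\|f\|_1-S)\,dE\leq\delta.
\end{equation}
We have $S\leq\rho\|f\|_1$ almost everywhere, and $S\leq C_\delta$ with $C_\delta$ independent of $\eta$ and $m$. Put
\[
Z_i(E)=1-\prod_{k\in\Lambda_N}\big(1-\chi_i(k)F(\lambda_N(k)-E)\big).
\]
For numbers in $[0,1]$ one has $|\prod a_i-\prod b_i|\leq\sum|a_i-b_i|$. Hence (S1), (S2), \eqref{choice} and the uniform continuity of $f$ give
\begin{equation}\label{trunc}
\limsup_{N\to\infty}\int\phi\,\Big|\prod_{E'\in\Sigma_N}(1-F(E'-E))-\prod_i(1-Z_i)\Big|\,dE\leq\delta.
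\end{equation}

For a set $I$ of indices, let $X_I$, $\bar X_I$ and $Z_I$ be the products of $X[\chi_i]$, $\bar X[\chi_i]$ and $Z_i$ over $i\in I$. The Bonferroni inequalities give $0\leq X[\chi_i]-Z_i\leq X[\chi_i,\chi_i]$, and also
\[
\Big|\prod_i(1-Z_i)-\sum_{|I|<m}(-1)^{|I|}Z_I\Big|\leq\sum_{|I|=m}Z_I.
\]
Therefore
\[
\Big|\prod_i(1-Z_i)-\sum_{|I|<m}(-1)^{|I|}X_I\Big|\leq\sum_{|I|=m}X_I+\sum_{|I|<m}\sum_{i\in I}X[\chi_i,\chi_i]X_{I\setminus\{i\}}.
\]
By the claim, the right-hand side has a weak limit bounded by $S^m/m!+\eta Se^S$, and the alternating sum converges weakly to $\sum_{|I|<m}(-1)^{|I|}\bar X_I$. The latter differs from $\prod_i(1-\bar X[\chi_i])$ by at most $S^m/m!$. This product differs from $e^{-S}$ by at most $\eta S$. Together with \eqref{choice} and \eqref{trunc}, this bounds the left-hand side of \eqref{main} by
\[
2\delta+2\eta\,C_\delta e^{C_\delta}\|\phi\|_1+\frac2{m!}\int\phi\,\min\{C_\delta,\rho\|f\|_1\}^m\,dE.
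\]
Letting $\eta\to0$ and then $\delta\to0$ proves \eqref{main}. For the last assertion, let $m\to\infty$ before $\delta\to0$.
\end{proof}

\section{Proof of Proposition \ref{prop}}\label{secvar}

We first reduce the problem to one about random cubic polynomials. For a smooth function $u$ on a convex set and nodes $p_0,\dots,p_3$ in that set, not necessarily distinct, the Kergin interpolant \cite{ker,mm} is the cubic polynomial
\[
x\mapsto\sum_{i=0}^3\int_{\Delta_i}D^iu(s_0p_0+\cdots+s_ip_i)(x-p_0,\dots,x-p_{i-1})\,ds.
\]
Here $\Delta_i$ is the standard $i$-simplex, of volume $1/i!$. The interpolant agrees with $u$ at the nodes and depends continuously on them. It is the Taylor polynomial of $u$ when all nodes coincide.

In Case I, let $\cP$ be the space of polynomials of degree at most $3$ on $\R^d$, and put $\ell_k(P)=P(k)$. In Case II, let $\cP$ be the space of such polynomials on $\R$, and put $\ell_k(P)=k_1^2P(k_2/k_1)$. Fix a Euclidean norm on $\cP$. A \emph{configuration} is a choice of four nodes in each $U_j$; when fewer nodes are needed we repeat them. Given a configuration, let $P_j(v)\in\cP$ be the interpolant of $\lambda(v,\cdot)$ at the nodes in $U_j$ in Case I, and of $\Phi(v,\cdot)$ at their slopes in Case II. Thus
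\[
\lambda(v,k)=\ell_k(P_j(v))\quad\text{for every node }k\in U_j.
\]
By freeness and continuity, we can choose $J$, $\cU$ and the balls $U_j$ so that $\cU\times U_j\subset\cR$ and, for every $v\in\cU$ and every configuration, the derivative of $(P_1,\dots,P_r)$ maps $\operatorname{span}\{e_1,\dots,e_J\}$ onto $\cP^r$.

Condition on the variables $\omega_i$, $i>J$, in \eqref{law}. Then $v\in\cU$ means that $\omega=(\omega_1,\dots,\omega_J)$ lies in an open set $\Omega\subset\R^J$. It suffices to prove \eqref{cor1} and \eqref{cor2} for Lebesgue almost every $\omega\in\Omega$. By monotonicity and approximation from a countable family, we may fix smooth nonnegative $f$, $\chi_j$ and $\phi$. Fix also a nonnegative $w\in C_c^\infty(\Omega)$ and write $\langle Y\rangle=\int Yw\,d\omega$.

From now on all nodes lie in the supports of the $\chi_j$, so the configurations range over a compact set. Since $\omega\mapsto(P_1,\dots,P_r)$ is a submersion, the following hold uniformly in the configuration.
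\begin{enumerate}
\item[(a)] The image of $w\,d\omega$ in $\cP^r$ has bounded density and bounded support.
\item[(b)] For $(P_1^*,\dots,P_r^*)$ in a bounded subset of $\cP^r$, there is a vector field $\mathcal Z$, bounded in $C^\infty$ near $\operatorname{supp}w$, with $\mathcal ZP_j=P_j^*$ for all $j$.
\end{enumerate}
Implied constants do not depend on $N$ or on the configuration.

\begin{lemma}\label{lemmom}
Fix $C>0$ and a compact set $\cC\subset U_j$. For $1\leq p\leq4$ put
\[
M_p=\sum_{\kappa_0,\dots,\kappa_{p-1}\in\cC\cap\Lambda_N}{\rm Leb}\{P\in\cP:|P|\leq C,\ |\ell_{\kappa_i}(P)-E|\leq CN^{-d}\text{ for all }i\}.
\]
Then $M_1,M_2\lesssim1$ and $M_4\lesssim N^{3/4}$. The bounds are uniform for $E\in\R$ in Case I, and for $E$ in a compact subset of $(0,\infty)$ in Case II.
\end{lemma}

\begin{proof}
\emph{Case I.} Let $\delta_i=\min_{l<i}|\kappa_i-\kappa_l|$ for $i\geq1$. A product of $i$ affine functions gives a bounded element of $\cP$ that vanishes at $\kappa_0,\dots,\kappa_{i-1}$ and is at least $\delta_i^i$ at $\kappa_i$. So $\ell_{\kappa_i}$ has distance $\gtrsim\delta_i^i$ from the span of the preceding functionals. The measure in question is therefore
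\[
\lesssim N^{-d}\prod_{i=1}^{p-1}\min\{1,N^{-d}\delta_i^{-i}\}.
\]
Sum over $\kappa_{p-1},\dots,\kappa_0$ in this order. The sum over $\kappa_i$, $i\geq1$, is
\[
\lesssim1+\sum_{q\in\Z^d,\ 0<|q|\lesssim N}\min\{1,N^{i-d}|q|^{-i}\}.
\]
This is $O(1)$ for $i=1$, $O(\log N)$ for $i=2$, and $O(N^{2/3})$ for $i=3$. The sum over $\kappa_0$ has $O(N^d)$ terms.

\emph{Case II.} Let $\theta_i$ be the slope of $\kappa_i$, and write $P=\sum_ic_i\Pi_i$ in the Newton basis $\Pi_i(x)=\prod_{l<i}(x-\theta_l)$. The $c_i$ are bounded coordinates on $\{|P|\le C\}$, with constant Jacobian. The $i$th constraint involves only $c_0,\dots,c_i$. We sum over $\kappa_i$ and integrate over $c_i$, starting with the largest $i$. The step $i=0$ contributes $O(1)$.

Let $i\geq1$ and $P_0=\sum_{l<i}c_l\Pi_l$. For a dyadic $\tau$ with $N^{-2}\leq\tau\lesssim1$, consider the points $\kappa_i=k$, of slope $\theta$, with $|\Pi_i(\theta)|+N^{-2}\asymp\tau$. The admissible $c_i$ have measure $O(N^{-2}/\tau)$, and there are none unless $|k_1^2P_0(\theta)-E|\lesssim\tau$. The slope $\theta$ lies in one of $i$ intervals of length $O(\tau^{1/i})$. For small $\tau$ we also have $P_0(\theta)\gtrsim1$ and $k_1=(E/P_0(\theta))^{1/2}+O(\tau)$. Hence $k$ lies within $O(\tau)$ of at most $i$ arcs of length $O(\tau^{1/i})$. The number of such grid points is $O((1+N\tau^{1/i})(1+N\tau))$, a bound that is trivial for $\tau\asymp1$. The $i$th step thus contributes
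\[
\lesssim\sum_\tau N^{-2}\tau^{-1}(1+N\tau^{1/i})(1+N\tau)\lesssim1+N^{1-2/i}.
\]
This is $O(1)$ for $i=1,2$ and $O(N^{1/3})$ for $i=3$.
\end{proof}

Next we split $F$ into a slowly varying part and an oscillating part. Let $\eps>0$ be small in terms of $d$, and put $T=N^{1-\eps}$. Take a real Schwartz function $\beta$ whose Fourier transform equals $1$ near the origin, and set
\[
\tilde F=F*\big(T\beta(T\,\cdot)\big),\qquad G=F-\tilde F.
\]
Then $|\tilde F(t)|+T^{-1}|\tilde F'(t)|\lesssim N^{-d}T(1+T|t|)^{-2}$ and $\|G\|_1\lesssim N^{-d}$. Define $\tilde X[\chi]$ like $X[\chi]$, with $\tilde F$ in place of $F$. Since $\nabla\lambda\neq0$, replacing the sum over $\Lambda_N$ by an integral costs $O(T/N)$. The coarea formula then gives, uniformly in $E$,
\begin{equation}\label{smooth}
\tilde X[\chi_j]\to\bar X[\chi_j],\qquad\sum_{k\in\Lambda_N}\chi_j(k)|\tilde F(\lambda_N(k)-E)|\lesssim1.
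\end{equation}

\begin{lemma}\label{lemosc}
Let $\mathcal Z$ be a vector field as in {\rm(b)}. Suppose that $\mathcal Zu=\sigma+N^{-d}a$, where $u$ is real, $\sigma\geq N^{-1+2\eps}$ is a constant, and $a$ is bounded in $C^\infty$. Suppose that $\mathcal Z^iY=O(1)$ for every $i\geq0$. Then $\langle Y\,G(u)\rangle=O(N^{-M})$ for every $M$.
\end{lemma}

\begin{proof}
The Fourier transform of $G$ is bounded in $L^1$ and vanishes on $[-cT,cT]$. Hence $G$ has successive primitives $G_n=O(T^{-n})$. We have $G(u)=((\mathcal Zu)^{-1}\mathcal Z)^nG_n(u)$, and $\sigma/\mathcal Zu$ is bounded in $C^\infty$ for large $N$. Integrating by parts $n$ times gives the bound $O((\sigma T)^{-n})=O(N^{-n\eps})$.
\end{proof}

The hypothesis on $Y$ allows factors $F(u')$ and $G(u')$ whenever $N^d\mathcal Zu'$ is bounded in $C^\infty$. All sums below have polynomially many terms, so the terms covered by Lemma \ref{lemosc} are negligible.

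\begin{lemma}\label{lempair}
For almost every $\omega$, $\int\phi\,X[\chi_0,\chi_1]\,dE\to\int\phi\,\bar X[\chi_0]\bar X[\chi_1]\,dE$.
\end{lemma}

\begin{proof}
Splitting the second factor $F$ gives
\[
\int\phi\,X[\chi_0,\chi_1]\,dE=\int\phi\,X[\chi_0]\tilde X[\chi_1]\,dE+O(N^{-d}T)+D_N,
\]
where $D_N=\sum_{k\neq k'}G_{k,k'}$ and
\[
G_{k,k'}=\chi_0(k)\chi_1(k')\int\phi(\lambda_N(k)-t)F(t)\,G(\lambda_N(k')-\lambda_N(k)+t)\,dt.
\]
Convergence of Riemann sums gives $X[\chi_0]\rightharpoonup\bar X[\chi_0]$. By \eqref{smooth}, it remains to prove that $D_N\to0$ almost everywhere.

We have $|G_{k,k'}|\lesssim N^{-d}K(\lambda(k')-\lambda(k))$, where
\[
K(t)=\mathbf 1_{\{|t|\leq CN^{-d}\}}+N^{-d}T(1+T|t|)^{-2},\qquad K\lesssim1,\quad\|K\|_1\lesssim N^{-d}.
\]
Testing on polynomials of degree at most one shows that $|\ell_{k'}-\ell_k|\gtrsim|k'-k|$ in both cases. By (a),
\begin{equation}\label{first}
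\langle|G_{k,k'}|\rangle\lesssim N^{-2d}|k-k'|^{-1},\qquad\sum_{k\neq k'}\langle|G_{k,k'}|\rangle\lesssim1.
\end{equation}
For two pairs $(k,k')$ and $(l,l')$, let $\sigma$ be the maximum of $(\ell_{l'}-\ell_l)(P^*)$ over $|P^*|\le1$ with $(\ell_{k'}-\ell_k)(P^*)=0$. Use the four points as nodes. By (b) and Lemma \ref{lemosc}, the term $\langle G_{k,k'}G_{l,l'}\rangle$ is negligible unless
\begin{equation}\label{unres}
\sigma<N^{-1+2\eps}.
\end{equation}

\emph{Case I.} Write $k'-k=q/N$, $l'-l=q'/N$ and $l+l'-k-k'=p/N$, with $q,q',p\in\Z^d$. By symmetry we may assume that $|q|\leq|q'|$. Test on linear functions, and on quadratic forms centered at $(k+k')/2$. This gives
\begin{equation}\label{sig}
\sigma\gtrsim N^{-1}\operatorname{dist}(q',\R q)+N^{-2}|q'||p|.
\end{equation}
By (a), and after summing over $k$, the terms satisfying \eqref{unres} contribute to $\langle D_N^2\rangle$ at most a constant times
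\begin{equation}\label{sum}
N^{-d}\sum_{0<|q|\lesssim N}\frac{N^{1-d}}{|q|}\sum_{q',p}\min\{1,N^{-d}/\sigma\}.
\end{equation}
Here $\sigma$ may be replaced by its lower bound \eqref{sig}. The inner sum is restricted to $|q|\le|q'|\lesssim N$, $\operatorname{dist}(q',\R q)\lesssim N^{2\eps}$ and $|p|\lesssim N^{1+2\eps}/|q'|$. In the exponents below, $C$ depends only on $d$.

For $p\neq0$ we bound the minimum by a constant times $N^{2-d}/(|q'||p|)$. The sum over $p$ is then $O(N^{1+C\eps}|q'|^{-d})$, and the subsequent sum over $q'$ is $O(N^{1+C\eps}|q|^{1-d})$. These terms contribute $O(N^{2-2d+C\eps})$ to \eqref{sum}.

For $p=0$ there are $O(N^{1+C\eps})$ vectors $q'$. This gives $O(N^{1-d+C\eps})$, which suffices if $d\geq3$. If $d=2$, then \eqref{sig} gives $\sigma\gtrsim N^{-2}|\det(q,q')|$. Each integer value of the determinant is taken by $O(N\gcd(q)/|q|)$ vectors $q'$. So the contribution is
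\[
\lesssim N^{-2}\log N\sum_{0<|q|\lesssim N}\frac{\gcd(q)}{|q|^2}\lesssim N^{-2}(\log N)^3.
\]
Hence $\langle D_N^2\rangle\lesssim N^{-2+C\eps}$, which is summable over all $N$.

\emph{Case II.} Write $D_N=D_N'+D_N''$, where $D_N'$ contains the pairs whose slopes differ by at most $N^{-\eps}$. By \eqref{first}, $\langle|D_N'|\rangle\lesssim N^{-\eps}\log N$.

Consider two pairs occurring in $D_N''$. Test on the monic cubic that vanishes at the slopes of $k,k',l$, and then on the one that vanishes at the slopes of $k,k',l'$. We find that \eqref{unres} forces the slopes of both $l$ and $l'$ to lie within $O(N^{-1+4\eps})$ of the slope of $k$ or of $k'$. Given $(k,k')$, these two thin sectors contain $O(N^{1+4\eps})$ points $l$. Since $\lambda$ has a positive radial derivative, for each $l$ and $\omega$ the sum of $K(\lambda(l')-\lambda(l))$ over $l'$ in the sectors is $O(N^{8\eps})$. Thus the sum of $|G_{l,l'}|$ over these pairs is $O(N^{-1+12\eps})$ for every $\omega\in\operatorname{supp}w$. By \eqref{first}, $\langle(D_N'')^2\rangle\lesssim N^{-1+12\eps}$. So $\langle|D_N|\rangle$ is summable over the powers of $2$.

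In both cases $D_N\to0$ almost everywhere on $\{w>0\}$, and $w$ is arbitrary.
\end{proof}

\begin{lemma}\label{lemdec}
Let $r\geq2$, and let $Y$ be the left-hand side of \eqref{cor1} or \eqref{cor2} with the factor $X[\chi_r]$ removed. Then for almost every $\omega$,
\[
D_N=\int\phi\,Y\,\big(X[\chi_r]-\tilde X[\chi_r]\big)\,dE\to0.
\]
\end{lemma}

\begin{proof}
Put $G_k(E)=\chi_r(k)G(\lambda_N(k)-E)$. Then
\[
\langle D_N^2\rangle=\sum_{k,k'\in\Lambda_N}\iint\phi(E)\phi(E')\big\langle Y(E)Y(E')G_k(E)G_{k'}(E')\big\rangle\,dE\,dE'.
\]
After $Y(E)Y(E')$ is expanded, each term involves at most four points of each $U_j$. We use them as nodes.

Call $k$ and $k'$ \emph{close} if they differ by at most $CN^{-1+2\eps}$ in Case I, or if their slopes do in Case II. If they are not close, there is a bounded $P^*\in\cP$ with $\ell_k(P^*)=0$ and $\ell_{k'}(P^*)\geq N^{-1+2\eps}$. Apply (b) to $(0,\dots,0,P^*)$. Lemma \ref{lemosc} shows that these terms are negligible.

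Each $k$ is close to $O(\nu)$ points, where $\nu=N^{2d\eps}$ in Case I and $\nu=N^{1+2\eps}$ in Case II. Since $2Y(E)Y(E')\leq Y(E)^2+Y(E')^2$ and $\|G\|_1\lesssim N^{-d}$, the close pairs contribute
\[
\lesssim\nu N^{-d}\int\phi(E)\Big\langle Y(E)^2\sum_k|G_k(E)|\Big\rangle dE\lesssim\nu N^{-d}\sup_E\big\langle Y^2(X[\chi_r]+1)\big\rangle.
\]
The last step uses \eqref{smooth}. By (a), the supremum is at most a constant times $(M_2+M_4)M_2^{r-2}(M_1+1)$. In Case II, $Y$ is supported in a fixed compact subset of $(0,\infty)$ for large $N$, so Lemma \ref{lemmom} applies in both cases. We obtain $\langle D_N^2\rangle\lesssim\nu N^{3/4-d}$. This is summable over all $N$ in Case I, and over the powers of $2$ in Case II.
\end{proof}

\begin{proof}[\bf Proof of Proposition \ref{prop}]
We add the factors one at a time. For $r=1$, \eqref{cor1} is the convergence of Riemann sums, and \eqref{cor2} is Lemma \ref{lempair}. Suppose that $Y\rightharpoonup\bar Y$, with $Y$ as in Lemma \ref{lemdec}. Since $Y\geq0$, \eqref{smooth} gives $Y\tilde X[\chi_r]\rightharpoonup\bar Y\bar X[\chi_r]$. By Lemma \ref{lemdec}, $YX[\chi_r]$ has the same limit for almost every $\omega$.
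\end{proof}

\section{Proof of Theorem \ref{thmsch}}

Let $\cF=\mathcal O=C^\infty(\T^d;\R)$ and $\mathcal K=(0,1/2)\times(0,1)^{d-1}$. Let $\cR$ be the set of $(V,s,k)\in\cF\times\N\times\mathcal K$ such that $\lambda_V^s(k)$ is a simple eigenvalue and $\nabla_k\lambda_V^s(k)\neq0$. Set $\lambda=\lambda_V^s(k)$, $\mu=0$ and $\alpha=0$. Simple eigenvalues depend analytically on $(V,k)\in C(\T^d)\times\R^d$, so this is a band family. We treat it as Case I.

A \emph{$J$-slice} is an affine subspace $V+\operatorname{span}\{e_1,\dots,e_J\}$. By Fubini's theorem, a Borel set has probability zero if, for some $J$, it meets every $J$-slice in a Lebesgue null set.

\begin{lemma}\label{lemsimple}
For almost every $V$, the set $\cR_V$ has full measure in $\N\times\mathcal K$.
\end{lemma}

\begin{proof}
Fix $s$, $k$ and $V^0$. For $V$ in a small convex neighborhood $\cU$ of $V^0$, the eigenvalues issuing from $\lambda_{V^0}^s(k)$ form an isolated group, whose discriminant is analytic in $V$. Choose $V\in\cU$ for which the group has the largest number of distinct members. Suppose one of them has two orthonormal eigenfunctions $\psi_1,\psi_2$. No small perturbation splits it, so $\int W\bar\psi_1\psi_2=0$ for every $W\in\cF$. This contradicts unique continuation.

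Hence the discriminant is nonzero on a dense open subset of $\cU$. Each $V'\in\cU$ therefore has a neighborhood and an integer $J$ with the following property: the discriminant does not vanish identically on the intersection of $\cU$ with any $J$-slice through that neighborhood. Its zero set in such a slice is null. Thus $\lambda_V^s(k)$ is simple for almost every $V$.

By Fubini's theorem, for almost every $V$ all eigenvalues are simple at almost every $k$. By Thomas's theorem \cite{tho}, no band function is constant on an open set. By analyticity, its gradient is nonzero almost everywhere.
\end{proof}

The next lemma is the main step.

\begin{lemma}\label{lemrank}
Let $(s_j,\kappa_j)$, $1\leq j\leq r$, be distinct points of $\cR_{V^0}$. Let $c=(c_{j\beta})$ be a nonzero real array, indexed by $j$ and by multi-indices $|\beta|\leq3$. Then the Hessian at $V^0$ of the function
\[
\mathcal Q(V)=\sum_{j,\beta}c_{j\beta}\,\partial_k^\beta\lambda_V^{s_j}(\kappa_j)
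\]
has infinite rank.
\end{lemma}

\begin{proof}
Write $V=V^0$, and extend the Hessian to a complex bilinear form $B$. Consider a simple eigenvalue $\lambda$ for \eqref{floq}, with normalized eigenfunction $\psi$. Let $R$ be the inverse of $H-\lambda$ on $\psi^\perp$, extended by $R\psi=0$. The Hessian of $\lambda$ is
\begin{equation}\label{hess}
\lambda''(W,W')=-\int_{\T^d}\bar\psi\,W'R(W\psi)-\int_{\T^d}\psi\,W'\,\overline{R(\bar W\psi)}.
\end{equation}
By elliptic regularity, for smooth $W$ the functional $B(W,\cdot)$ is integration against a smooth function. Suppose that $B$ has finite rank. Then $B(W,W')=\sum a_{il}B(W_i,W)B(W_l,W')$ for finitely many smooth $W_i$. It follows that for every $g\in C^\infty(\T^d)$ and every $M$,
\begin{equation}\label{decay}
B(e^{i\xi\cdot x},ge^{-i\xi\cdot x})=O(|\xi|^{-M}),\qquad\xi\in2\pi\Z^d,\quad|\xi|\to\infty.
\end{equation}
We will contradict \eqref{decay}.

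Put $L=2i\xi\cdot\nabla-(H-\lambda)$ and $u_M=\sum_{n<M}|\xi|^{-2n-2}L^n\psi$. Then
\[
(H-\lambda)(e^{i\xi\cdot x}u_M)=e^{i\xi\cdot x}\psi-|\xi|^{-2M}e^{i\xi\cdot x}L^M\psi.
\]
The scalar product of $e^{i\xi\cdot x}u_M$ with $\psi$ decays faster than any power of $|\xi|$. Hence $R(e^{i\xi\cdot x}\psi)=e^{i\xi\cdot x}u_M+O(|\xi|^{-M})$ in $L^2$ of a period cell. This estimate may be differentiated in $k$, because $\lambda$, $\psi$ and $R$ depend smoothly on $k$.

Let $\gamma(x,y)=2\operatorname{Re}\big(\overline{\psi(x)}\psi(y)\big)$, and note that $H_x\gamma=\lambda\gamma$. Insert the expansion into both terms of \eqref{hess}, write $H_x$ in place of $\lambda$, and apply $\sum c_{j\beta}\partial_k^\beta$. We obtain
\begin{multline}\label{expand}
B(e^{i\xi\cdot x},ge^{-i\xi\cdot x})\\
=-\sum_{n<M}|\xi|^{-2n-2}\int_{\T^d}g(x)\big[(2i\xi\cdot\nabla_y+H_x-H_y)^n\Gamma\big](x,x)\,dx+O(|\xi|^{-M}).
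\end{multline}
Here $\Gamma=\sum c_{j\beta}\partial_k^\beta\gamma_j|_{k=\kappa_j}$, where $\gamma_j$ is the kernel $\gamma$ for the band $s_j$. The function $\Gamma$ is smooth on $\R^d\times\R^d$ and invariant under simultaneous integer translations of $x$ and $y$.

We claim that $\Gamma\not\equiv0$. By \eqref{floq}, the function $n\mapsto\Gamma(x,y+n)$ on $\Z^d$ is a sum of polynomials multiplied by the characters $e^{\pm2\pi i\kappa_j\cdot n}$. By the choice of $\mathcal K$, no $\kappa_j$ is congruent to any $-\kappa_l$ modulo $\Z^d$. Let $b$ be the largest $|\beta|$ for which some $c_{j\beta}$ is nonzero, and let $\kappa$ be a corresponding $\kappa_j$. The degree $b$ part of the polynomial multiplying $e^{2\pi i\kappa\cdot n}$ is
\[
\sum_{j:\,\kappa_j=\kappa}\ \sum_{|\beta|=b}c_{j\beta}(2\pi in)^\beta\,\overline{\psi_j(x)}\psi_j(y).
\]
The eigenfunctions $\psi_j$ in this sum are orthonormal, so it does not vanish identically. This proves the claim.

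Next, $\Gamma$ does not vanish to infinite order at all points of the diagonal. Indeed, choose $x$ with $\Gamma(x,\cdot)\not\equiv0$. This function is annihilated by $\prod_j(H-\lambda_V^{s_j}(\kappa_j))^4$. Apply the factors one at a time, and stop at the last nonzero function. It solves one equation $(H-\lambda)u=0$. If $\Gamma(x,\cdot)$ vanished to infinite order at $x$, so would $u$. This is impossible by strong unique continuation \cite{aro}.

Let $\nu\geq0$ be the least order of a derivative of $\Gamma$ that is nonzero somewhere on the diagonal. Then $p(x,\xi)=[(\xi\cdot\nabla_y)^\nu\Gamma](x,x)$ is not identically zero. The operator
\[
H_x-H_y=(\nabla_x+\nabla_y)\cdot(\nabla_y-\nabla_x)+V(x)-V(y)
\]
lowers the order of vanishing on the diagonal by at most one, since $\nabla_x+\nabla_y$ is tangent to the diagonal. So the terms with $n<\nu$ in \eqref{expand} vanish, and
\[
B(e^{i\xi\cdot x},ge^{-i\xi\cdot x})=-(2i)^\nu|\xi|^{-2\nu-2}\int_{\T^d}g(x)p(x,\xi)\,dx+O(|\xi|^{-\nu-3}).
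\]
Choose a nonzero $\xi_0\in2\pi\Z^d$ with $p(\cdot,\xi_0)\not\equiv0$, and take $g=p(\cdot,\xi_0)$ and $\xi=t\xi_0$, $t\in\N$. The main term is a nonzero multiple of $t^{-\nu-2}$, which contradicts \eqref{decay}.
\end{proof}

The following argument is in the spirit of the transversality methods of Uhlenbeck \cite{uhl}. Generic linear independence of squared Dirichlet eigenfunctions was proved by Privat and Sigalotti \cite{ps}. Here we need independence for uncountably many tuples at once, and this is where infinite rank is used.

\begin{lemma}\label{lemfree}
Almost every $V$ is $m$-free for every $m$.
\end{lemma}

\begin{proof}
Fix $r$ and $s_1,\dots,s_r$. Let $y=(\kappa_1,\dots,\kappa_r,c)$ collect the remaining data in Lemma \ref{lemrank}, and let $n_0$ be the number of real coordinates of $y$. A tuple fails to be free exactly when, for some $c\neq0$,
\begin{equation}\label{crit}
\partial_{e_i}\mathcal Q(V,y)=0\quad\text{for all }i.
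\end{equation}
Fix a point $(V^0,y^0)$. By Lemma \ref{lemrank} and the density of $\operatorname{span}\{e_i\}$, there is $J$ such that the matrix $(\partial_{e_i}\partial_{e_l}\mathcal Q)_{i,l\leq J}$ has rank greater than $n_0$ in a neighborhood of $(V^0,y^0)$. Restrict $V$ to a $J$-slice. In that neighborhood, the solutions $(V,y)$ of \eqref{crit} lie locally in a manifold of dimension $J+n_0-(n_0+1)=J-1$. Their projection to the slice is null. Countably many such neighborhoods, which may be taken closed in $V$ and compact in $y$, cover all $(V,y)$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thmsch}]
Let $\Sigma_N$ be the multiset of the numbers $\lambda_V^s(k)$ with $s\in\N$ and $k\in N^{-1}\Z^d\cap([0,1/2]\times[0,1)^{d-1})$. The band functions are even and periodic, so the underlying set of $\Sigma_N$ is $\{E_i^N\}_{i\geq1}$. Condition (S1) is obvious. Condition (S2) holds with $\rho=\rho_V/2$, by Lemma \ref{lemsimple} and the continuity of the band functions.

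By Lemma \ref{lemfree} and Theorem \ref{thmgen}, the left-hand side of \eqref{main} is zero for almost every $V$. The factor multiplying $\phi$ there is bounded, so we may take $\phi=|I|^{-1}\mathbf 1_I$. Writing $1-f=e^{-h}$ with $0\leq h\in C_c(\R)$, we obtain convergence of Laplace functionals. Hence $N^d(\Sigma_N-E)$ converges in distribution to the stated process \cite{kal}. The limit has no multiple points, so the convergence persists when multiplicities are discarded. This proves (1).

Let $a_N(t)$ be the measure of the set of $E\in I$ for which $[E,E+tN^{-d}]$ contains no eigenvalue. By (1), $a_N(t)\to\int_Ie^{-t\rho}$. Let $b_N(t)$ be the quotient in (2). Considering each gap separately, we find for $0<\tau<t$ that
\[
\frac{a_N(t)-a_N(t+\tau)}\tau-O(N^{-d})\leq b_N(t)\leq\frac{a_N(t-\tau)-a_N(t)}\tau+O(N^{-d}).
\]
Letting $N\to\infty$ and then $\tau\to0$ proves (2) for $t>0$. For $t=0$, the lower bound follows by monotonicity and the upper bound from (S2).
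\end{proof}

\section{Proof of Theorems \ref{thmgraph} and \ref{thmsurf}}

\begin{proof}[\bf Proof of Theorem \ref{thmgraph}]
Let $\cR$ be the set of $(A,s,k)$ with $k\in(0,1)^d$ such that the $s$th eigenvalue $\lambda_A^s(k)$ is simple and has nonzero gradient. We use Case I with $\mu=0$ and $\alpha=0$.

Real trigonometric polynomials of degree at most $2m+1$ have arbitrary $3$-jets at any $m$ distinct points of $\T^d$. Indeed, for one of the points $\kappa$, form the product of $\big(\sum_i\sin^2\pi(k_i-\kappa_i')\big)^2$ over the other points $\kappa'$. Multiplying it by cubic polynomials in the functions $\sin2\pi(k_i-\kappa_i)$ gives every $3$-jet at $\kappa$, and the zero $3$-jet at each $\kappa'$.

Let $(s_j,\kappa_j)$ be at most $m$ distinct points of $\cR_A$, with eigenprojections $\pi_j(k)$, and let $P_j$ be real cubic polynomials. Choose $A'\in\cF_{Q,D}$ whose $3$-jet at each $\kappa\in\{\kappa_j\}$ is that of $\sum_{j:\,\kappa_j=\kappa}P_j(k)\pi_j(k)$. The derivative of $\lambda_A^{s_j}$ in the direction $A'$ is $\operatorname{Tr}(\pi_jA')$, which has the same $3$-jet as $P_j$ at $\kappa_j$. So every $A$ is $m$-free.

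For fixed $k$, the map $A\mapsto(A(k),\nabla A(k))$ is linear and onto the $(d+1)$-tuples of Hermitian matrices. Hence $(A,s,k)\in\cR$ for all $s\le Q$ and almost every $A$. By Fubini's theorem, (S2) holds for almost every $A$, and (S1) is obvious. Now apply Theorem \ref{thmgen}.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thmsurf}]
Put $z=\tanh x$. Then $g=a(x)(dx^2+d\vartheta^2)$ with $a(x)=e^{2u(\tanh x)}\cosh^{-2}x$. Since $g$ is simple, $a$ has a single critical point, a nondegenerate maximum with value $a_*$. The eigenvalues of $-\Delta_g$ are the numbers $E_{l,j}$, $l,j\geq0$, with eigenfunctions $e^{\pm il\vartheta}\psi(x)$, where $\psi$ has $j$ zeros. For $l\geq1$ and $h=E_{l,j}^{-1/2}$, this means that $-l^2h^2$ is the $j$th eigenvalue of $-h^2\partial_x^2-a$ on $\R$, counting from $j=0$.

We use the Bohr--Sommerfeld rule for a single well \cite{cdv05}; for its application to surfaces of revolution see \cite{cdv80}. Uniformly in compact subsets of $(-a_*,0)$, the $j$th eigenvalue $\mathcal E$ of $-h^2\partial_x^2-a$ is determined by
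\begin{equation}\label{bs}
2\int(a+\mathcal E)_+^{1/2}dx+h^2S_2(\mathcal E)+O(h^3)=2\pi h\Big(j+\frac12\Big).
\end{equation}
Here $S_2$ is a universal constant times $\frac d{d\mathcal E}\int a''(a+\mathcal E)_+^{-1/2}dx$. Both coefficients are given by integrals over the regular closed curves $\xi^2-a(x)=\mathcal E$, so they depend smoothly on $\mathcal E$ and $u$.

The function
\[
\Theta(y)=\frac1\pi\int(ya(x)-1)_+^{1/2}dx
\]
is an increasing diffeomorphism of $(1/a_*,\infty)$ onto $(0,\infty)$. Let $\Phi=\Theta^{-1}$. With $y=E_{l,j}/l^2$ and $\theta=(j+\frac12)/l$, equation \eqref{bs} becomes $\Theta(y)+l^{-2}\Theta_2(y)+O(l^{-3})=\theta$, where $\Theta_2$ is smooth in $y$ and $u$. Therefore, uniformly for $\theta$ in compact subsets of $(0,\infty)$,
\[
E_{l,j}=l^2\Phi(\theta)-\frac{\Theta_2}{\Theta'}(\Phi(\theta))+O(1/l).
\]
This places us in Case II, with $\alpha=(0,\frac12)$,
\[
\lambda(k)=k_1^2\Phi(k_2/k_1),\qquad\mu(k)=-\frac{\Theta_2}{\Theta'}(\Phi(k_2/k_1)),
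\]
and $\Sigma_N=\{N^{-2}E_{l,j}:l,j\geq0\}$. We have just verified (S1). The region $\{\lambda\leq1\}$ has area
\[
\frac1\pi\int_0^\infty\!\!\int(a(x)-k_1^2)_+^{1/2}dx\,dk_1=\frac14\int a\,dx=\rho.
\]
So Weyl's law gives (S2), with density $\rho\mathbf 1_{(0,\infty)}$.

We now check freeness. Denote variations with respect to $u$ by a dot. Since $\dot\Phi=-(\dot\Theta/\Theta')\circ\Phi$, it suffices to prescribe the $3$-jets of
\[
\dot\Theta(y)=\frac{y^{1/2}}{2\pi}\int\dot a(x)\,(a(x)-1/y)_+^{-1/2}dx
\]
at distinct points $y_1,\dots,y_r$. Take $\dot a$ compactly supported in the half-line where $a'>0$, and use $t=a(x)$ as the variable. The integral becomes $\int\zeta(t)(t-1/y)_+^{-1/2}dt$, where $\zeta\in C_c^\infty(0,a_*)$ is arbitrary. The distributions $\partial_t^n(t-1/y_i)_+^{-1/2}$, $0\leq n\leq3$, are linearly independent on $(0,a_*)$, because their singularities differ in location or in order. Hence all jets are attained. By density, they are attained by variations in $\operatorname{span}\{e_i\}$. So every simple metric is $m$-free for every $m$.

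By Theorem \ref{thmgen}, for almost every $u$, every $f\in C_c(\R)$ with $0\leq f\leq1$, and every $\tau\in[1,4]$,
\[
4^{-n}\int_0^{\tau4^n}\prod_{l,j}\big(1-f(E_{l,j}-E)\big)\,dE\to\tau e^{-\rho\|f\|_1},\qquad n\to\infty.
\]
The left-hand side is $1$-Lipschitz in $\tau$, so the convergence is uniform in $\tau$. Every $L\geq1$ has the form $\tau4^n$. The Laplace functionals thus converge as $L\to\infty$ through all real values. Both assertions now follow as in the proof of Theorem \ref{thmsch}.
\end{proof}

\end{document}
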